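\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}

\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition} \newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark} \newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\def\im{{\rm i}}
\numberwithin{equation}{section}

\begin{document}

\title{On the selection of solitary waves at large energy in the cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which solitary waves can appear in the asymptotics of a generic solution of the cubic NLS in $\R^3$. The potential is any Schwartz function, the nonlinearity has either sign and the data have any size. Consider the data in $H^1$ whose solution resolves into radiation and solitary waves, with the space--time bounds usual in asymptotic stability. We prove that they form a meagre set if one of the waves travels, or if the trapped wave lies on a given branch of saddle points of the energy at fixed mass (with a condition on the nodal set for complex profiles). No spectral hypothesis and no Fermi Golden Rule are needed, and the saddles may be linearly stable.
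\end{abstract}

\section{Introduction}\label{sec:intr}

This paper is about solutions of arbitrary size of
\begin{equation}\label{eq:NLS}
\im u_t=Hu+\sigma|u|^2u,\quad (t,x)\in\R^{1+3},\qquad u(0)=u_0\in H^1,
\end{equation}
with $H=-\Delta+V$. There are only two standing hypotheses.
\begin{itemize}
\item[(H1)] $V$ is a real valued Schwartz function, possibly $0$.
\item[(H2)] $\sigma=1$ or $\sigma=-1$.
\end{itemize}
With $\langle f,g\rangle=\Re\int f\overline g\,dx$, the conserved mass and energy are
\begin{equation*}
M(u)=\langle u,u\rangle,\qquad E(u)=\langle Hu,u\rangle+\frac\sigma2\int|u|^4dx .
\end{equation*}

\begin{definition}[Standing waves]\label{def:sw}
A \textit{standing wave} is a nonzero $Q\in H^1$ such that $HQ+\sigma|Q|^2Q=\omega Q$ for a number $\omega=\omega(Q)<0$. The standing waves of the equation with $V$ replaced by $0$ are called \textit{free}. Set
\begin{equation}\label{eq:q}
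H_Q=H+\sigma|Q|^2-\omega,\qquad q_Q(v)=\langle H_Qv,v\rangle+2\sigma\int\big(\Re(\overline Qv)\big)^2dx .
\end{equation}
Thus $q_Q$ is the quadratic part of $E-\omega M$ at $Q$. We call $Q$ a \textit{saddle} if $q_Q(v)<0$ for some $v\in H^1$ with $\langle v,Q\rangle=0$.

A \textit{branch} is a set $\K$ of standing waves, compact in $H^1$ and invariant under $Q\mapsto e^{\im\vartheta}Q$, for which there is $\mathcal E\in C^2((0,\infty),\R)$ with $\mathcal E'<0$ and
\begin{equation}\label{eq:branch}
E(Q)=\mathcal E(M(Q)),\qquad \omega(Q)=\mathcal E'(M(Q))\qquad\text{for all }Q\in\K .
\end{equation}
\end{definition}

Since $dE=\omega\,dM$ at a standing wave, any compact $C^1$ arc of standing waves along which the mass has nonzero derivative generates a branch. Every real standing wave which changes sign is a saddle, see the proof of Lemma \ref{lem:neg}. For complex profiles we will use the following condition, which allows vortex lines.
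\begin{itemize}
\item[(N)] Either $Q$ is real up to a constant phase, or the set $\{Q=0\}$ has zero capacity.
\end{itemize}

\begin{definition}[Resolution]\label{def:res}
A solution of \eqref{eq:NLS} \textit{resolves} if it is defined and bounded in $H^1$ on $[0,\infty)$ and if, for some $J\ge0$ and all large $t$,
\begin{equation}\label{eq:res}
u(t,x)=(Q_0+A_0)(t,x)+\sum_{j=1}^Je^{\im\xi_j(t)\cdot x}(Q_j+A_j)(t,x-y_j(t))+\eta(t,x),
\end{equation}
where the terms are measurable in $t$ and have the following properties (see Sect.~\ref{subsec:not} for $\Sigma_4$).
\begin{itemize}
\item[(R1)] $Q_0(t)$ is $0$ or a standing wave, and is bounded in $\Sigma_4$. For $j\ge1$, $Q_j(t)$ is a continuous curve in a compact set of free standing waves.
\item[(R2)] The $\xi_j$ are bounded, the $y_j$ are Lipschitz, and the limits $\mathbf v_j=\lim_{t\to\infty} y_j(t)/t$ exist and are distinct. If $V\neq0$ they are nonzero. If $V=0$ we put $Q_0=A_0=0$.
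\item[(R3)] $\eta\in L^2_tW^{1,6}_x$, and $A_j\in L^\infty_t\Sigma_4\cap L^p_t\Sigma_4$ for all $j$ and some $p<\infty$.
\end{itemize}
\end{definition}

Here $\eta$ is the radiation. The $A_j$ contain the internal oscillations of the waves, and can decay like an arbitrarily small power of $t$. We can now state the main result.

\begin{theorem}\label{thm:main}
Assume $(\mathrm{H1})$--$(\mathrm{H2})$.
\begin{itemize}
\item[(1)] The set of the $u_0$ whose solution resolves with $J\ge1$ is meagre in $H^1$.
\item[(2)] Let $\K$ be a branch of saddles satisfying $(\mathrm N)$. The set of the $u_0$ whose solution resolves with $Q_0(t)\in\K$ for all large $t$ is meagre in $H^1$.
\end{itemize}
\end{theorem}

For the focusing equation without potential this has the following consequence, in which the number and the shape of the solitons are unrestricted.

\begin{theorem}\label{thm:free}
Let $V=0$ and $\sigma=-1$. There is a dense $G_\delta$ set $\mathcal G\subset H^1$ such that, if $u_0\in\mathcal G$ and the solution resolves, then it contains no soliton and $\|u(t)-e^{\im t\Delta}\eta_+\|_{H^1}\to0$ as $t\to+\infty$ for some $\eta_+\in H^1$.
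\end{theorem}

The expected picture of the large time dynamics of \eqref{eq:NLS} has two parts, see \cite{SW,Tao1,Tao2}. The first says that bounded solutions split into solitary waves and radiation. The second says that generically only energetically stable waves survive. Theorem \ref{thm:main} concerns the second part.

Most of the literature on it deals with small solutions. Soffer and Weinstein \cite{SW} and Tsai and Yau \cite{TY1} treat localized data when $H$ has two eigenvalues $e_1<e_2$ with $2e_2>e_1$, in which case the excited state is linearly unstable. For more eigenvalues under similar conditions see \cite{NPT}. Families of solutions converging to excited states are built in \cite{TY2,GP}. Our starting point is the theorem of Cuccagna and Maeda \cite{CM}, see also \cite{CM2}. For any number of simple eigenvalues, under nonresonance conditions and a Fermi Golden Rule, they prove that every solution small in $H^1$ converges to one standing wave plus radiation. They show that excited states are orbitally unstable, and suggest that the solutions converging to them are confined to a manifold. In Remark \ref{rem:small} we check that their solutions with nonzero limit resolve in the sense of Definition \ref{def:res}. These include an open set of solutions converging to ground states, so meagreness in Theorem \ref{thm:main} is not caused by (R1)--(R3) alone.

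At large energy, the results known to us use exponential instability. For $V=0$ and $\sigma=-1$, Schlag \cite{Sch}, Beceanu \cite{Be} and Nakanishi and Schlag \cite{NS} construct and study the center--stable manifold of the ground state. Closest in spirit to Theorem \ref{thm:main} is the work of Jia, Liu, Schlag and Xu \cite{JLSX1,JLSX2} on the defocusing energy critical wave equation with a potential. They prove that the data scattering to an unstable steady state form a manifold of finite codimension. In their problem a saddle is automatically linearly unstable and the speed of propagation is finite. Both facts fail for the NLS. Here a saddle can be linearly stable, and instability is then usually deduced from a Fermi Golden Rule, see \cite{Cu,CM3}. The spectrum of the linearization at a general large standing wave is not known, and we do not use it.

We now describe the proof. Radiation removes positive amounts of mass and of energy. So a localized state lying below the curve $E=\mathcal E(M)$ should be unable to come back to $\K$. This observation is the basis of the instability proof in \cite[Sect.~7]{CM}, and an energy comparison is also central in \cite{JLSX1,JLSX2}. Given a solution approaching $\K$, we want to push it below the curve by a small change of $u_0$. We add to $u_0$ a few fast pulses, placed so far away that they reach the solitary wave at a very late time $T$. A fast pulse multiplies the solitary wave by a phase, the X--ray transform of its intensity, much as in the high velocity limit of Enss and Weder \cite{EW}. In Sect.~\ref{sec:neg} we show that a suitable sequence of such phases lowers the energy.

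The main obstacle is the infinite speed of propagation. The pulses are felt long before they arrive, and their effect may be amplified by a factor $e^{CT}$. They could therefore meet a state very different from the one for which they were prepared. Moreover a fixed free wave cannot be exponentially small in the past near the origin, because its time spectrum is a half line, see Khalfin \cite{Kh}. The key step, in Sect.~\ref{sec:causal}, shows that on an interval of length $T$ a frequency of order $\log T$ is enough to overcome this. We construct an exact perturbation of the solution which is exponentially small ahead of an accelerating plane front. To do so we split each source in a part evolved forward in time and a part evolved backward. Kenig, Ponce and Vega \cite{KPV} use such a splitting for linear exponential weights. Our weight has to be constant behind the front, and the splitting comes from a weighted $\overline\partial$ problem.

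The collision is computed in Sect.~\ref{sec:coll}. In Sect.~\ref{sec:noret} we prove that the solution then stays away from $\K$ for too long to be compatible with a uniform version of (R3). In Sect.~\ref{sec:proof} this gives Theorem \ref{thm:main}.

Our results have several limitations. We do not prove that solutions resolve. Genericity is meant in the sense of Baire, and we prove neither a statement about measures nor a manifold structure. The size of our perturbation is a negative power of $\log T$, and this is why we need the exponent $p$ in (R3): solutions which converge only at a logarithmic rate are not covered. Finally, we do not know whether (N) is necessary.

\section{Notation, linearization and local estimates}\label{sec:setup}

\subsection{Notation}\label{subsec:not}
\begin{itemize}
\item We write $x=(x_1,x')\in\R\times\R^2$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The Schwartz space is $\mathcal S$.
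\item We set $\D=\im\partial_t+\Delta$ and $F(u)=Vu+\sigma|u|^2u$, so that \eqref{eq:NLS} reads $\D u=F(u)$.
\item We set $W=W^{1,6}\subset L^\infty$. On $\R^3$, and on any half space,
\begin{equation}\label{eq:prod}
\|fg\|_{H^1}\lesssim\|f\|_W\|g\|_{H^1}.
\end{equation}
\item $\|f\|_{\Sigma_4}=\sum_{|\alpha|+|\beta|\le4}\|x^\alpha\partial^\beta f\|_{L^2}$. By Sobolev embedding,
\begin{equation}\label{eq:tail}
\|f\|_{W(|x|>R)}\lesssim R^{-2}\|f\|_{\Sigma_4}\quad\text{for }R\ge1 .
\end{equation}
\item For an interval $I$ let $\|U\|_{S(I)}=\|U\|_{L^\infty(I,H^1)}+\|\D U\|_{L^1(I,H^1)}$. The endpoint Strichartz estimate \cite{KT} gives $\|U\|_{L^2(I,W)}\lesssim\|U\|_{S(I)}$. The $H^1$ solutions of \eqref{eq:NLS} belong to $S(I)$ for compact $I$, see \cite{Caz}.
\item $\nu$ is a parameter tending to $+\infty$, and
\begin{equation}\label{eq:param}
\kappa=\nu^{-11},\qquad \ell=e^{\sqrt\nu}.
\end{equation}
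Implicit constants never depend on $\nu$. A quantity is \textit{negligible} if it is $O(\nu^{-k})$ for every $k$. For instance $\ell^{-c}$ and $\ell^Ce^{-c\nu}$ are negligible for all $c,C>0$.
\end{itemize}

\subsection{Linearization}\label{subsec:lin}

By elliptic regularity and exponential decay, a compact set of standing waves is bounded in $\mathcal S$. By unique continuation, $\{Q\neq0\}$ is dense for each standing wave $Q$. The linearization of \eqref{eq:NLS} at $e^{-\im\omega t}Q$, in the rotating frame, is $\dot v=\LL v$ with
\begin{equation}\label{eq:L}
\LL v=-\im\big(H_Qv+2\sigma Q\Re(\overline Qv)\big).
\end{equation}
This is a bounded $\R$--linear perturbation of $\im\Delta$, so it generates a strongly continuous group on each $H^s$. The group fixes $\im Q$. It preserves $q_Q(v)$, $\langle v,Q\rangle$ and the pairing $\langle\im v,w\rangle$ between $H^1$ and $H^{-1}$. Finally, $q_Q(v+c\,\im Q)=q_Q(v)$ for $c\in\R$.

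\subsection{Local estimates}

The constants in this subsection are unchanged if $V$ is translated. If $U\in S(I)$ and $\D U=F(U)+e$, then
\begin{equation}\label{eq:incr}
\frac d{dt}M(U)=-2\langle U,\im e\rangle,\qquad
\frac d{dt}E(U)=-2\langle\nabla U,\im\nabla e\rangle-2\langle F(U),\im e\rangle .
\end{equation}

\begin{lemma}\label{lem:stab}
Let $|I|\le1$ and $s\in I$. For $j=1,2$ let $U_j\in S(I)$ solve $\D U_j=F(U_j)+e_j$, with $\|U_j\|_{L^\infty H^1}\le B$ and $\|e_j\|_{L^1H^1}\le1$. Then $\|U_j\|_{S(I)}\le C(B)$ and
\begin{equation*}
\|U_1-U_2\|_{L^\infty H^1}\le C(B)\big(\|U_1(s)-U_2(s)\|_{H^1}+\|e_1-e_2\|_{L^1H^1}\big).
\end{equation*}
\end{lemma}
\begin{proof}
Since $\|U\|_{L^\infty}^2\lesssim\|U\|_{L^6}\|U\|_W$, on each subinterval $I'$ we have $\|U_j\|_{S(I')}\lesssim1+B+B^2|I'|^{1/2}\|U_j\|_{S(I')}$. This gives the first bound. The second follows from \eqref{eq:prod} and Gronwall's inequality.
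\end{proof}

The next smoothing effect is of a known type, compare \cite[Prop.~4.5]{Tao1}.

\begin{lemma}\label{lem:smooth}
If $|I|\le1$ then $\|F(U)\|_{L^1(I,H^{21/20})}\lesssim\|U\|_{S(I)}+\|U\|_{S(I)}^3$.
\end{lemma}
\begin{proof}
Kato smoothing bounds $VU$ in $L^2H^{3/2}$. For the cubic term we can assume $\|U\|_{S(I)}=1$. Let subscripts denote Littlewood--Paley projections. The bilinear Strichartz estimate, see \cite[Sect.~4]{KV}, states that for $K_1\ll K_2$
\begin{equation*}
\|(e^{\im t\Delta}f_{K_1})(e^{\im t\Delta}g_{K_2})\|_{L^2_{t,x}}\lesssim K_1K_2^{-1/2}\|f\|_{L^2}\|g\|_{L^2}.
\end{equation*}
With Duhamel's formula it yields $\|U_{\le K}\nabla U_{>K^4}\|_{L^2_{t,x}}\lesssim K^{-1}$ for large $K$. Also $\|U_{>K}\|_{L^2L^\infty}\lesssim K^{-1/2}$ by Bernstein's inequality. Hence $\||U|^2\nabla U_{>K^4}\|_{L^1L^2}\lesssim K^{-1/2}$. The part of $\nabla(|U|^2U)$ containing $\nabla U_{\le K^4}$ is $O(K^4)$ in $L^1H^1$ by \eqref{eq:prod}. So $\|\nabla(|U|^2U)_{>K^5}\|_{L^1L^2}\lesssim K^{-1/2}$, and we sum over dyadic $K$.
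\end{proof}

\section{Negative directions}\label{sec:neg}

To $g\in\mathcal S$ and $\theta\in\{2\}\times\R^2$ we associate the function
\begin{equation}\label{eq:phi}
\varphi_{g,\theta}(x)=\int_\R|g(x-s\theta)|^2ds .
\end{equation}
It belongs to $W^{1,\infty}$ and depends continuously on $g$. We will see that a pulse with envelope $g$ and direction $\theta$ displaces $Q$ by a positive multiple of $-\im\sigma\varphi_{g,\theta}Q$.

\begin{lemma}\label{lem:neg}
Suppose that $Q$ is a saddle satisfying $(\mathrm N)$, or that $V=0$, $\sigma=-1$ and $Q$ is any standing wave. Then there are distinct times $t_1,\dots,t_n\ge0$, vectors $\theta_k\in\{2\}\times\R^2$ and functions $g_k\in e^{\im(1+t_k)\Delta}C_c^\infty$ such that
\begin{equation}\label{eq:v}
v=-\sum_{k=1}^ne^{-t_k\LL}(\im\sigma\varphi_{g_k,\theta_k}Q)\quad\text{satisfies}\quad\langle v,Q\rangle=0,\quad q_Q(v)<0 .
\end{equation}
\end{lemma}
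\begin{proof}
{\bf Step 1}. Let $\mathcal C$ be the convex cone of all sums as in \eqref{eq:v}, with arbitrary $t_k\in\R$ and $g_k\in\mathcal S$. Its elements are orthogonal to $Q$. It is enough to find one with $q_Q<0$. Indeed, a common shift of the $t_k$ does not change $q_Q$, and the other requirements are then met by a small perturbation of the $t_k$ and $g_k$.

Let $Y$ be the closed real span in $H^1$ of the vectors
\begin{equation*}
e^{t\LL}\big(\im\cos(\mathbf k\cdot x+\alpha)Q\big),\qquad t,\alpha\in\R,\quad\mathbf k\in\R^3 .
\end{equation*}
For a dense set of $\mathbf k$ there is $\theta\in\{2\}\times\R^2$ orthogonal to $\mathbf k$. Split $x=x_\parallel+x_\perp$ relative to $\theta$ and take
\begin{equation*}
g=\cos\big((\mathbf k\cdot x+\alpha)/2\big)\,e^{-|x_\parallel|^2-|x_\perp|^2/R}.
\end{equation*}
As $R\to\infty$, $\varphi_{g,\theta}Q$ tends in $H^1$ to a positive multiple of $(1+\cos(\mathbf k\cdot x+\alpha))Q$. Replacing $\alpha$ by $\alpha+\pi$ changes the sign of the cosine. So $Y$ lies in the closure of $\mathcal C+\R\,\im Q$, and it suffices to find a vector of $Y$ with $q_Q<0$.

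{\bf Step 2}. Let $V=0$ and $\sigma=-1$. Expanding at $\mathbf k=0$ we get $\im|x|^2Q\in Y$. By invariance, $Y$ contains $\LL(\im|x|^2Q)=-4v$, where $v=x\cdot\nabla Q+\frac32Q$. This $v$ is the derivative at $\lambda=1$ of $Q_\lambda=\lambda^{3/2}Q(\lambda\,\cdot)$. We have $M(Q_\lambda)=M(Q)$ and $E(Q_\lambda)=\lambda^2\|\nabla Q\|_{L^2}^2-\frac12\lambda^3\|Q\|_{L^4}^4$. Differentiating once and twice,
\begin{equation}\label{eq:poh}
\|\nabla Q\|_{L^2}^2=\tfrac34\|Q\|_{L^4}^4,\qquad q_Q(v)=-\tfrac34\|Q\|^4_{L^4}<0 .
\end{equation}

{\bf Step 3}. Let now $Q$ be a saddle satisfying (N). Consider any $w\in H^{-1}$ with $\langle\im v,w\rangle=0$ for all $v\in Y$, and set $w(t)=e^{t\LL}w$. Then the Fourier transform of $\Re(\overline Qw(t))$ vanishes. In view of \eqref{eq:L},
\begin{equation}\label{eq:ann}
\Re(\overline Qw(t))=0\quad\text{and}\quad w(t)=e^{-\im tH_Q}w\qquad\text{for all }t .
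\end{equation}
Integrating in $t$ against the Fourier transform of a function $\beta\in C_c^\infty(\R)$, we obtain $\overline Q\beta(H_Q)w+Q\beta(-H_Q)\overline w=0$. The spectrum of $H_Q$ in $(-\infty,0]$ is a finite set $\Lambda$. If $\beta$ is supported in $(0,\infty)\setminus(-\Lambda)$, the second term is $0$. The continuous function $\beta(H_Q)w$ then vanishes on $\{Q\neq0\}$, hence everywhere. So $w$ is a finite sum of eigenfunctions of $H_Q$, and belongs to every $H^s$. Differentiating \eqref{eq:ann} at $t=0$ gives
\begin{equation}\label{eq:ann2}
\Re(\overline Qw)=0,\qquad\Re\big(\overline{\im Q}\,H_Qw\big)=0 .
\end{equation}

Suppose $Q$ is real, as we can if it has constant phase. Then \eqref{eq:ann2} says that $w$ is purely imaginary and $H_Qw=0$. By the Hahn--Banach theorem, $Y$ contains all $v$ with $\Re v\perp\ker H_Q$. If $Q$ changes sign, $0$ is not the lowest eigenvalue of $H_Q$. For the positive ground state $\phi$ of $H_Q$ we then have $\im\phi\in Y$ and $q_Q(\im\phi)=\langle H_Q\phi,\phi\rangle<0$. If $Q$ does not change sign, $\ker H_Q=\C Q$. Then $Y$ contains all $v$ with $\langle v,Q\rangle=0$, and we use that $Q$ is a saddle.

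Suppose finally that $Z=\{Q=0\}$ has zero capacity. Then $Z$ is a null set and $\R^3\setminus Z$ is connected. Also, there are real $\chi_j\in C_c^\infty(\R^3\setminus Z)$ with $\chi_jw\to w$ in $H^1$. By \eqref{eq:ann2}, $w=\im Q\vartheta$ outside $Z$ with $\vartheta$ real and smooth, and $\langle H_Qw,w\rangle=0$. Since $H_QQ=0$,
\begin{equation*}
\int|Q|^2|\nabla(\chi_j\vartheta)|^2dx=\langle H_Q\chi_jw,\chi_jw\rangle\to0 .
\end{equation*}
Hence $\vartheta$ is constant and $w\in\R\,\im Q$. Again $Y$ contains all $v$ with $\langle v,Q\rangle=0$.
\end{proof}

\section{Causal perturbations}\label{sec:causal}

For $-e^{\nu/200}\le t\le-1$ we consider the front $x_1=X(t)$, where
\begin{equation}\label{eq:X}
X(t)=-\nu|t|+64|t|\log|t| .
\end{equation}
For large $\nu$ we have $\nu/2\le X'(t)\le\nu$ and $-\nu|t|\le X(t)\le-\nu|t|/2$. For $k=0,1$ set
\begin{equation}\label{eq:norm}
\|f\|_{t,k}=\sup_{0\le\mu\le1}e^{-|t|\mu^2}\big\|e^{\mu(x_1-X(t))}f\big\|_{H^k}.
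\end{equation}
The values $\mu=0$ and $\mu=1$ give, for large $\nu$,
\begin{equation}\label{eq:ahead}
\|f\|_{H^k}\le\|f\|_{t,k},\qquad\|f\|_{H^k(x_1>-\nu|t|/4)}\le e^{-\nu|t|/8}\|f\|_{t,k}.
\end{equation}
The following lemma is proved in Appendix \ref{app:split}.

\begin{lemma}[Splitting Lemma]\label{lem:split}
For $s\in[-e^{\nu/200},-1]$ there are linear operators $\Pi_s^\pm$ on $\{\|f\|_{s,0}<\infty\}$, measurable in $s$, with $\Pi_s^++\Pi_s^-=1$ and with the following properties. The constant $C$ is absolute.
\begin{itemize}
\item[(1)] $\|e^{\im(t-s)\Delta}\Pi^\pm_sf\|_{t,k}\le C\|f\|_{s,k}$ for $k=0,1$ and all $t\in[-e^{\nu/200},-1]$ with $\pm(t-s)\ge0$.
\item[(2)] $\|e^{x_1}e^{-\im(1+s)\Delta}\Pi_s^+f\|_{L^2}\le Ce^{-|s|}\|f\|_{s,0}$.
\item[(3)] $\|\Pi^+_sf\|_{H^1}\le C\sup_{0\le\mu\le1}\|P_\nu(e^{\mu(x_1-X(s))}f)\|_{H^1}$, where $P_\nu$ is the Fourier projection on the frequencies with first component at most $\nu$.
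\end{itemize}
\end{lemma}

We use it first to make a solution receive a prescribed fast wave at time $-1$.

\begin{proposition}\label{prop:causal}
There is an absolute constant $\epsilon_1>0$ for which the following holds, uniformly under translations of $V$. Let $\ell\le T\le e^{\nu/200}$, and let $u$ solve $\D u=F(u)$ on $[-T,-1]$ with $\|u\|_{L^\infty H^1}\lesssim1$. Set
\begin{equation*}
\mathfrak n(t)=\|V\|_{W^{1,\infty}(x_1<-\nu|t|/8)}+\|u(t)\|^2_{W(x_1<-\nu|t|/8)}
\end{equation*}
and assume that
\begin{equation}\label{eq:quiet}
\int_{-T}^{-1}\mathfrak n\,dt\le\epsilon_1\qquad\text{and}\qquad\int_{-\ell}^{-1}\mathfrak n\,dt\text{ is negligible}.
\end{equation}
Let $f$ satisfy $\|f\|_{-1,1}\lesssim\nu^{-4}$, with $\|\Pi^+_{-1}f\|_{H^1}$ negligible. Then for large $\nu$ there is a solution $\widetilde u$ of the same equation on $[-T,-1]$ with $\|\widetilde u-u\|_{L^\infty H^1}\lesssim\nu^{-4}$ and
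\begin{equation}\label{eq:arrive}
\widetilde u(-1)=u(-1)+f+f_1+f_2,
\end{equation}
where $\|f_1\|_{H^1}\lesssim\nu^{-12}$ and $\|f_2\|_{L^2(|x|<\ell/2)}$ is negligible.
\end{proposition}
\begin{proof}
Define
\begin{equation*}
Ge(t)=-\im\int_{-T}^te^{\im(t-s)\Delta}\Pi_s^+e(s)\,ds+\im\int_t^{-1}e^{\im(t-s)\Delta}\Pi_s^-e(s)\,ds
\end{equation*}
and $\|h\|_{\mathbf X}=\sup_t\|h(t)\|_{t,1}+\|h\|_{L^2W}$. Then $\D Ge=e$. By claim (1) of Lemma \ref{lem:split} and the Strichartz estimate, $\|Ge\|_{\mathbf X}\le C\int\|e(s)\|_{s,1}ds$.

Let $\chi_t$ be a fixed smooth function of $x_1/(\nu|t|)$, equal to $1$ for $x_1\le-\nu|t|/4$ and to $0$ for $x_1\ge-\nu|t|/8$. Put $\mathcal N(h)=\chi_t(F(u+h)-F(u))$. Applying \eqref{eq:prod} with the exponential weight on the factor $h-h'$, we get
\begin{equation}\label{eq:lip}
\|\mathcal N(h)-\mathcal N(h')\|_{t,1}\le C\big(\mathfrak n(t)+\|h\|_W^2+\|h'\|_W^2\big)\|h-h'\|_{t,1}
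\end{equation}
with $C$ absolute. If $\epsilon_1$ is small, the contraction principle yields a solution of
\begin{equation}\label{eq:fix}
h=e^{\im(t+1)\Delta}\Pi^-_{-1}f+G\mathcal N(h),\qquad\|h\|_{\mathbf X}\lesssim\nu^{-4}.
\end{equation}

We have $\D(u+h)-F(u+h)=(\chi_t-1)(F(u+h)-F(u))$. By \eqref{eq:prod} and \eqref{eq:ahead}, this is $O(e^{-\nu|t|/8})$ in $L^1([t-1,t],H^1)$. Let $\widetilde u$ be the solution with $\widetilde u(-T)=(u+h)(-T)$. As long as $\|\widetilde u-u-h\|_{H^1}\le1$, iteration of Lemma \ref{lem:stab} gives, with $C$ independent of $\nu$,
\begin{equation}\label{eq:shadow}
\|(\widetilde u-u-h)(t)\|_{H^1}\lesssim\sum_{j\ge0}C^{j}e^{-\nu(|t|+j)/8}\lesssim e^{-\nu|t|/8}.
\end{equation}
So $\widetilde u$ exists and satisfies \eqref{eq:shadow} on all of $[-T,-1]$. Finally,
\begin{equation*}
h(-1)=f-\Pi^+_{-1}f-\im\Big(\int_{-T}^{-\ell}+\int_{-\ell}^{-1}\Big)e^{-\im(1+s)\Delta}\Pi_s^+\mathcal N(h)(s)\,ds .
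\end{equation*}
Let $f_2$ be the contribution of $[-T,-\ell]$. By claim (2) of Lemma \ref{lem:split} it is $O(e^{-\ell/2})$ in $L^2(|x|<\ell/2)$. The contribution of $[-\ell,-1]$ is $O(\nu^{-12})$ in $H^1$ by \eqref{eq:quiet}, \eqref{eq:lip} and \eqref{eq:fix}. We put it in $f_1$, together with $-\Pi^+_{-1}f$ and the error in \eqref{eq:shadow}.
\end{proof}

By duality and time reversal, Lemma \ref{lem:split} also controls a wave beyond a receding front. For $1\le t\le e^{\nu/200}$ set
\begin{equation*}
\|z\|_t^*=\sup\big\{\langle z,f(-\,\cdot)\rangle:\ \|f\|_{-t,0}\le1\big\}.
\end{equation*}

\begin{lemma}\label{lem:dual}
If $|z|\le|z'|$ then $\|z\|_t^*\le\|z'\|_t^*$, and
\begin{equation}\label{eq:dual1}
\|z\|_{L^2(x_1>\nu t)}\le\|z\|_t^*\le\|z\|_{L^2(x_1>\nu t/4)}+e^{-\nu t/8}\|z\|_{L^2}.
\end{equation}
Let $[a,b]\subset[1,e^{\nu/200}]$, $z\in C([a,b],L^2)$ and $\D z\in L^1L^2$. Then, with $C$ absolute,
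\begin{equation}\label{eq:dual2}
\sup_{a\le t\le b}\|z(t)\|_t^*\le C\Big(\|z(a)\|_a^*+\|z(b)\|_b^*+\int_a^b\|\D z(t)\|_t^*dt\Big).
\end{equation}
\end{lemma}
\begin{proof}
The norm $\|f\|_{t,0}$ depends only on $|f|$, and equals $\|f\|_{L^2}$ if $f$ is supported in $\{x_1\le X(t)\}$. With \eqref{eq:ahead} this gives the first sentence. Next let $\check z(t,x)=\overline z(-t,-x)$, so that $|\D\check z|(t,x)=|\D z|(-t,-x)$. Take $s\in[-b,-a]$ and $\|f\|_{s,0}\le1$, and set $f^\pm(t)=e^{\im(t-s)\Delta}\Pi_s^\pm f$. Then $\frac d{dt}\langle\check z,f^\pm\rangle=-\langle\im\D\check z,f^\pm\rangle$. We integrate over $[s,-a]$ for the sign $+$ and over $[-b,s]$ for the sign $-$. Adding the results and using claim (1) of Lemma \ref{lem:split}, we obtain \eqref{eq:dual2}.
\end{proof}

\section{The collision}\label{sec:coll}

In this section and the next, $\K$ is a branch whose elements satisfy the hypothesis of Lemma \ref{lem:neg}. The parameter $\nu$ runs through a sequence, and $Q=Q_\nu\in\K$ converges to some $Q_\infty$ in $H^1$, hence in $\mathcal S$. We write $\omega=\omega(Q)$. Let $t_k,\theta_k,g_k,v$ be given by Lemma \ref{lem:neg} for $Q_\infty$, and let $t_0=1+4\max_{k\ge1} t_k$. Set
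\begin{equation*}
\phi_k=\nu\theta_k\cdot x-\nu^2|\theta_k|^2t,\qquad a_k^0(t,x)=\big(e^{\im(t-t_k)\Delta}g_k\big)\big(x-2\nu(t-t_k)\theta_k\big).
\end{equation*}
Then $e^{\im\phi_k}a_k^0$ is a free wave which crosses the origin at time $t_k$. We define
\begin{equation}\label{eq:f}
f=\nu^{-5}\sum_{k=1}^ne^{\im\phi_k}a_k^0\big|_{t=-1}.
\end{equation}

\begin{remark}\label{rem:f}
For bounded $\xi\in\R^3$, the function $e^{\im\xi\cdot x}f$ satisfies the hypotheses on $f$ in Proposition \ref{prop:causal}. Indeed $X(-1)=-\nu$, and $a_k^0(-1)$ is a translate of a fixed $C_c^\infty$ function, supported in $\{x_1\le-3\nu\}$. So for $0\le\mu\le1$ the functions $e^{\mu(x_1+\nu)+\im\xi\cdot x}a_k^0(-1)$ are translates of a bounded family in $\mathcal S$. The first component of $\nu\theta_k$ is $2\nu$, and we apply claim (3) of Lemma \ref{lem:split}.
\end{remark}

\begin{proposition}\label{prop:coll}
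Let $U\in S([-1,t_0])$ satisfy
\begin{equation}\label{eq:U}
\begin{aligned}
&\|U\|_{L^\infty H^1}\lesssim1,\qquad\|U(-1)-Q-f\|_{H^1}\lesssim\nu^{-12},\\
&\|\D U-F(U)\|_{L^1H^1}\text{ is negligible}.
\end{aligned}
\end{equation}
Then
\begin{equation}\label{eq:after}
U(t_0)=e^{-\im\omega(t_0+1)}(Q+\kappa v_\nu)+w(t_0),
\end{equation}
where $v_\nu$ and $w$ have the following properties.
\begin{itemize}
\item[(1)] $v_\nu\to v_\infty$ in $H^1$, with $\langle v_\infty,Q_\infty\rangle=0$ and $q_{Q_\infty}(v_\infty)<0$.
\item[(2)] $\D w=0$, $\|w\|_{L^\infty H^1}\lesssim\nu^{-4}$, and $\sup_{t\ge t_0}\|w(t)\|_{H^1(x_1<2\nu t)}$ is negligible.
\end{itemize}
\end{proposition}
\begin{proof}
Let $Q^t=e^{-\im\omega(t+1)}Q$. Then
\begin{equation}\label{eq:expand}
\D(Q^t+h)-F(Q^t+h)=\mathcal Ph-\mathcal Q(h)-\sigma|h|^2h,
\end{equation}
where $\mathcal Ph=\D h-(V+2\sigma|Q|^2)h-\sigma(Q^t)^2\overline h$ and $\mathcal Q(h)=\sigma(2Q^t|h|^2+\overline{Q^t}h^2)$. We will find $h$ for which \eqref{eq:expand} is $O(\nu^{-12})$ in $L^1H^1$.

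{\bf Step 1}. Fix $k$. Let $\mathcal A$ be the class of the functions on $[-1,t_0]\times\R^3$, depending on $\nu$, all of whose derivatives $(\nu^{-1}\partial_t)^j\partial_x^\alpha$ are $O(\langle x-2\nu(t-t_k)\theta_k\rangle^{-N})$ for every $N$. Define $\mathcal A_0\subset\mathcal A$ in the same way with the bound $\langle x\rangle^{-N}\langle\nu(t-t_k)\rangle^{-N}$. We have $a_k^0\in\mathcal A$, and multiplication by $V$, $Q^t$ or $\overline{Q^t}$ maps $\mathcal A$ into $\mathcal A_0$. Any $b\in\mathcal A_0$ is negligible in $\mathcal S$ at $t=-1$ and at $t=t_0$, and
\begin{equation}\label{eq:A0}
\|b\|_{L^1H^1}\lesssim\nu^{-1},\qquad\|e^{\im j\phi_k}b\|_{L^1H^1}\lesssim1\quad\text{for }|j|\le2 .
\end{equation}
The operators
\begin{equation*}
\D_j:=e^{-\im j\phi_k}\D e^{\im j\phi_k}=(j-j^2)\nu^2|\theta_k|^2+\im\partial_t+2\im j\nu\theta_k\cdot\nabla+\Delta
\end{equation*}
have the following two properties for $b\in\mathcal A_0$.
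\begin{itemize}
\item[(a)] The solution of $\D_1a=b$, $a(-1)=0$, belongs to $\nu^{-1}\mathcal A$.
\item[(b)] If $j\neq0,1$ and $c=b/((j-j^2)\nu^2|\theta_k|^2)$, then $\D_jc-b\in\nu^{-1}\mathcal A_0$.
\end{itemize}
Property (b) is immediate. For (a), use the variable $x-2\nu(t-t_k)\theta_k$. The equation becomes the free Schr\"odinger equation, with a source whose Schwartz seminorms are $O(\nu^{-1})$ in $L^1_t$. Time derivatives are then estimated from the equation.

{\bf Step 2}. We construct $\Psi_k$ by successive corrections of $e^{\im\phi_k}a_k^0$. Suppose that
\begin{equation*}
\mathcal P\Psi_k=\nu^{-N}(e^{\im\phi_k}b_++e^{-\im\phi_k}b_-),\qquad b_\pm\in\mathcal A_0,
\end{equation*}
which is true at the start with $N=0$. Subtract from $\Psi_k$ the function $\nu^{-N}(e^{\im\phi_k}a+e^{-\im\phi_k}c)$, with $a$ given by (a) for $b_+$ and $c$ given by (b) for $b_-$ and $j=-1$. The new $\mathcal P\Psi_k$ has the same form, with $N+1$ in place of $N$. After seven steps,
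\begin{equation*}
\Psi_k=e^{\im\phi_k}a_k+e^{-\im\phi_k}c_k,\qquad a_k-a_k^0\in\nu^{-1}\mathcal A,\qquad c_k\in\nu^{-2}\mathcal A_0,
\end{equation*}
with $a_k(-1)=a_k^0(-1)$ and $\|\mathcal P\Psi_k\|_{L^1H^1}\lesssim\nu^{-7}$. Put $\Psi=\sum_k\Psi_k$.

{\bf Step 3}. The $t_k$ being distinct, the terms of $\mathcal Q(\Psi)$ involving two different pulses are negligible. So by \eqref{eq:A0}
\begin{equation*}
\mathcal Q(\Psi)=\sum_k\big(2\sigma Q^t|a_k^0|^2+\sigma e^{2\im\phi_k}\overline{Q^t}a_k^2\big)+O_{L^1H^1}(\nu^{-2}).
\end{equation*}
Two applications of (b) with $j=2$ give $c_k'\in\nu^{-2}\mathcal A_0$ with
\begin{equation*}
\mathcal P(e^{2\im\phi_k}c_k')=\sigma e^{2\im\phi_k}\overline{Q^t}a_k^2+O_{L^1H^1}(\nu^{-2}).
\end{equation*}
Let $\Phi_0$ solve $\mathcal P\Phi_0=2\sigma Q^t\sum_k|a_k^0|^2$ with $\Phi_0(-1)=0$. Set $\Phi=\Phi_0+\sum_ke^{2\im\phi_k}c_k'$ and $h=\nu^{-5}\Psi+\nu^{-10}\Phi$. In $L^\infty H^1\cap L^2W$ we have $\Psi=O(\nu)$ and $\Phi=O(1)$. By \eqref{eq:prod}, the expression \eqref{eq:expand} is then $O(\nu^{-12})$ in $L^1H^1$. Since $h(-1)-f$ is negligible, Lemma \ref{lem:stab} yields
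\begin{equation}\label{eq:close}
\|U(t_0)-Q^{t_0}-h(t_0)\|_{H^1}\lesssim\nu^{-12}=o(\kappa).
\end{equation}

{\bf Step 4}. Let $w$ be the free wave equal to $\nu^{-5}\sum_ke^{\im\phi_k}a_k$ at $t=t_0$. At a time $t\ge t_0$ its $k$--th pulse is centered at $2\nu(t-t_k)\theta_k$, whose first coordinate is at least $3\nu t$. The $H^1$ norm of its envelope, weighted by the $N$--th power of the distance from the center, is $O(t^N)$. This gives claim (2).

Denote by $\LL_\nu$ and $\LL_\infty$ the operators \eqref{eq:L} for $Q$ and $Q_\infty$. By Duhamel's formula,
\begin{equation*}
\nu\,e^{\im\omega(t_0+1)}\Phi_0(t_0)=-2\nu\sum_k\int_{-1}^{t_0}e^{(t_0-t)\LL_\nu}\big(\im\sigma|a_k^0(t)|^2Q\big)dt .
\end{equation*}
Substitute $t=t_k+s/(2\nu)$ and recall \eqref{eq:phi}. By dominated convergence the right hand side tends in $H^1$ to $v_\infty=e^{t_0\LL_\infty}v$. The terms $c_k$ and $c_k'$ are negligible at $t_0$. So \eqref{eq:close} and \eqref{eq:v} give \eqref{eq:after} and claim (1).
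\end{proof}

\section{No return}\label{sec:noret}

After the collision, $U-w$ lies below the curve $E=\mathcal E(M)$ by an amount of order $\kappa^2$. The outgoing wave $w$ carries much more energy than this, so we must show that it does not give any of it back.

\begin{proposition}\label{prop:noret}
There is an absolute constant $\epsilon_2>0$ for which the following holds. Fix $C_1$ and let $t_0\le L\le\nu^{C_1}$. Let $U\in S([-1,L])$ satisfy \eqref{eq:U} on $[-1,L]$ and
\begin{equation}\label{eq:ext}
\int_1^L\|U(t)\|^2_{L^\infty(x_1>\nu t/4)}dt\le\epsilon_2 .
\end{equation}
Let $t_*\in[t_0,L]$ and $Q'=e^{\im\xi\cdot x}Q''(x-y)$, with $Q''\in\K$, $|\xi|\le C_1$ and $|y|\le C_1t_*$. If $V\neq0$, assume $\xi=y=0$. Then for large $\nu$
\begin{equation*}
\|U(t_*)-w(t_*)-Q'\|_{L^4}>\kappa^3 .
\end{equation*}
\end{proposition}
\begin{proof}
Put $\rho=U-w$ and $r=\rho(t_*)-Q'$, and suppose that $\|r\|_{L^4}\le\kappa^3$ along a subsequence. All norms in time are on $[t_0,t_*]$. By Lemma \ref{lem:stab}, $\rho$ is bounded in $L^2W$ on unit intervals. Set
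\begin{equation*}
\mathfrak N=\sup_{t_0\le t\le t_*}\sum_{|\alpha|\le1}\|\partial^\alpha\rho(t)\|_t^* .
\end{equation*}
By \eqref{eq:dual1}, $\mathfrak N$ is finite and bounds $\|\rho(t)\|_{H^1(x_1>\nu t)}$.

{\bf Step 1}. Write $\D\rho=F(\rho)+e$. Let $w'$ be $w$ times a fixed smooth function of $x_1/(\nu t)$, equal to $0$ for $x_1\le\nu t$ and to $1$ for $x_1\ge2\nu t$. Set $e'=\sigma(|\rho+w'|^2(\rho+w')-|\rho|^2\rho)$. The functions $w-w'$ and $Vw'$ are negligible in $L^\infty H^1$. Hence $e-e'$ is negligible in $L^1H^1$. Moreover $e'$ is supported in $\{x_1\ge\nu t\}$, and
\begin{equation*}
|e'|+|\nabla e'|\lesssim(|w'|+|\nabla w'|)(|\rho|^2+|w'|^2)+|w'|(|\rho|+|w'|)|\nabla\rho| .
\end{equation*}
Since $w'=O(\nu^{-4})$ in $L^\infty H^1\cap L^2W$, H\"older's inequality and \eqref{eq:ext} give
\begin{equation}\label{eq:e'}
\|e'\|_{L^1H^1}\lesssim\nu^{-4}\mathfrak N+\nu^{-12}.
\end{equation}

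{\bf Step 2}. We apply \eqref{eq:dual2} to $\partial^\alpha\rho$ for $|\alpha|\le1$. By \eqref{eq:dual1}, the contributions of $Q$ at time $t_0$, of $Q'$ at time $t_*$ and of $V\rho$ are negligible. Next, $|\partial^\alpha(|\rho|^2\rho)|\le3|\rho|^2|\partial^\alpha\rho|$, and Lemma \ref{lem:dual} gives
\begin{equation*}
\big\||\rho|^2\partial^\alpha\rho\big\|_t^*\le\|\rho\|^2_{L^\infty(x_1>\nu t/4)}\mathfrak N+e^{-\nu t/8}\|\rho\|_{L^\infty}^2\|\rho\|_{H^1}.
\end{equation*}
Using \eqref{eq:after}, \eqref{eq:ext} and \eqref{eq:e'}, we obtain
\begin{equation*}
\mathfrak N\le C(\kappa+\|r\|_{H^1})+(C_0\epsilon_2+o(1))\mathfrak N
\end{equation*}
with $C_0$ absolute. For $\epsilon_2=1/(2C_0)$ this yields $\mathfrak N\lesssim\kappa+\|r\|_{H^1}$. We insert this in \eqref{eq:incr}, taking into account the support of $e'$:
\begin{equation}\label{eq:cons}
\begin{aligned}
&|M(\rho(t_*))-M(\rho(t_0))|+|E(\rho(t_*))-E(\rho(t_0))|\\
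&\qquad\lesssim\mathfrak N\|e'\|_{L^1H^1}+\|e-e'\|_{L^1H^1}=o(\kappa^2+\|r\|_{H^1}^2).
\end{aligned}
\end{equation}

{\bf Step 3}. Let $\mathcal J=E-\mathcal E\circ M$. By Proposition \ref{prop:coll}, $M(\rho(t_0))=M(Q)+o(\kappa)$. So \eqref{eq:branch} and Taylor's formula give
\begin{equation}\label{eq:J0}
\begin{aligned}
\mathcal J(\rho(t_0))&=(E-\omega M)(Q+\kappa v_\nu)-(E-\omega M)(Q)+o(\kappa^2)\\
&=\kappa^2q_{Q_\infty}(v_\infty)+o(\kappa^2).
\end{aligned}
\end{equation}
On the other hand, $Q'$ is a translate of a bounded family in $\mathcal S$, and $\|r\|_{L^4}\le\kappa^3$. Hence
\begin{equation*}
M(\rho(t_*))=M(Q')+\|r\|_{L^2}^2+O(\kappa^3),\quad E(\rho(t_*))=E(Q')+\|\nabla r\|_{L^2}^2+O(\kappa^3).
\end{equation*}
A standing wave has zero momentum, because its center of mass does not move. Thus $E(Q')=E(Q'')+|\xi|^2M(Q'')\ge\mathcal E(M(Q'))$. All the masses involved lie in a fixed compact subset of $(0,\infty)$, where $\mathcal E'$ is bounded and bounded away from $0$. It follows that for some $c>0$
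\begin{equation}\label{eq:J1}
\mathcal J(\rho(t_*))\ge c\|r\|_{H^1}^2-O(\kappa^3).
\end{equation}
Since $q_{Q_\infty}(v_\infty)<0$, formulas \eqref{eq:J0} and \eqref{eq:J1} contradict \eqref{eq:cons}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $m\ge3$ be an integer. We treat two situations at once.
\begin{itemize}
\item[(P)] \textit{Pinned wave}: $\K$ is a branch of saddles satisfying (N). We set $V_*=V$ and $\K_m=\K$.
\item[(T)] \textit{Travelling wave}: $\sigma=-1$ and $\K$ is a branch for the equation without potential. We set $V_*=0$ and $\K_m=\{e^{\im\xi\cdot x}Q:Q\in\K,\ |\xi|\le m\}$.
\end{itemize}
We denote by $F_*$ the function $F$ with $V$ replaced by $V_*$. Sections \ref{sec:coll}--\ref{sec:noret} will be applied to $F_*$. Fix an absolute constant $\epsilon>0$, small compared with $\epsilon_1$ and $\epsilon_2$, and let $\Omega_t=\{x_1<t/m\}$.

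\begin{definition}\label{def:B}
$\mathcal B_m$ is the set of the $u_0$ whose solution exists for all $t\ge0$ with $\|u(t)\|_{H^1}\le m$, and for which there are $y,b,\eta$, defined for $t\ge m$, with the following properties.
\begin{itemize}
\item[(1)] $y$ is $m$--Lipschitz and $|y(m)|\le m^2$. In case (P), $y=0$. In case (T) with $V\neq0$, the first component of $y(t)$ is at most $-t/m$.
\item[(2)] $u(t,\cdot+y(t))=b(t)+\eta(t)$ on $\Omega_t$, with $\|b\|_{L^\infty\Sigma_4}\le m$ and $\int_m^\infty\|\eta\|_{W(\Omega_t)}^2dt\le\epsilon^2$.
\item[(3)] $\int_m^\infty d^m\,dt\le m$, where $d(t)=\min\{1,\operatorname{dist}_{L^4(\Omega_t)}(u(t,\cdot+y(t)),\K_m)\}$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:B}
$\mathcal B_m$ is closed in $H^1$ and has empty interior.
\end{proposition}

\noindent\textit{Proof that Proposition \ref{prop:B} implies Theorem \ref{thm:main}.}
We begin with claim (1). There are no free standing waves for $\sigma=1$, so let $\sigma=-1$. In this paragraph $E$ is the energy without potential. For a free standing wave, the equation and \eqref{eq:poh} give $E(Q)=-\omega M(Q)$. The number $c(Q)=E(Q)M(Q)>0$ is invariant under the scaling $Q\mapsto\lambda Q(\lambda\,\cdot)$, and equals $(E+M)(Q)^2/4$ when $\omega=-1$. The functional $E+M$ is a polynomial on $H^1$ with Fredholm Hessian. By the \L ojasiewicz--Simon inequality \cite{Ch}, such a functional is locally constant on its critical set. So $c(Q)$ is locally constant, and by separability it takes countably many values. For each of these values $c$ and each $k\in\N$, the free standing waves with $c(Q)=c$ and $\|Q\|_{\Sigma_4}\le k$ form a branch, with $\mathcal E(M)=c/M$. Each curve $Q_j(t)$, $j\ge1$, in (R1) lies in one of these countably many branches.

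Suppose $u$ resolves with $J\ge1$, and label the waves so that $|\mathbf v_1|$ is maximal. Fix once and for all a countable dense set of unit vectors. It contains a vector $\mathbf n$ with $(\mathbf v_j-\mathbf v_1)\cdot\mathbf n>0$ for $j\ge2$ and, if $V\neq0$, with $\mathbf v_1\cdot\mathbf n<0$. Indeed, any vector close to $-\mathbf v_1/|\mathbf v_1|$ will do, and there is no condition if $\mathbf v_1=0$. Choose coordinates in which $\mathbf n$ is the first basis vector. Take $y=y_1$, and let $b$ be the term $j=1$ of \eqref{eq:res}, translated to the origin. For large $m$ the other waves are at distance at least $c_0t$ from $y(t)+\Omega_t$, with $c_0>0$ independent of $m$. By \eqref{eq:tail} their $W$ norms on this set are $O(t^{-2})$. The function $\eta$ in \eqref{eq:res} belongs to $L^\infty L^2\cap L^2L^6\subset L^{8/3}L^4$. So (R1)--(R3) imply $u_0\in\mathcal B_m$ for large $m$. There are countably many choices of $\K$, $\mathbf n$ and $m$, and claim (1) follows.

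In claim (2) we may now assume $J=0$. Then $u_0\in\mathcal B_m$ for large $m$ in case (P), with $b=Q_0+A_0$.
\qed

\subsection{Proof of Proposition \ref{prop:B}}

Consider a sequence of data in $\mathcal B_m$ converging in $H^1$. By Lemma \ref{lem:stab} the solutions converge in $H^1$, locally uniformly in $t$. Along a subsequence the curves $y$ converge locally uniformly, and the functions $b$ and $\eta$ converge weakly. The bounds pass to the limit by weak lower semicontinuity and Fatou's lemma. So $\mathcal B_m$ is closed. We now assume that $u_0$ is an interior point and derive a contradiction.

{\bf Step 1}. We choose the time of the collision. The function $\mathfrak d=d^m+\|\eta\|^2_{W(\Omega_t)}$ is integrable. By averaging, for each large $\nu$ there is $T\in[\frac12e^{\nu/200},e^{\nu/200}]$ with
\begin{equation}\label{eq:window}
\mathfrak d(T-1)+\int_{T-\ell}^T\mathfrak d\,dt\lesssim\ell e^{-\nu/200}.
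\end{equation}
We move the origin of space--time to $(T,y(T-1))$ and keep the same letters for the translated objects. Thus $u$ is defined on $[-T,\infty)$, and $|y(t)|\le m|t+1|$. In case (T) with $V\ne0$, the potential is now centered at a point with first coordinate at least $(T-1)/m$. By \eqref{eq:window} there are $Q\in\K$ and $|\xi|\le m$, with $\xi=0$ in case (P), such that
\begin{equation}\label{eq:atT}
\|u(-1)-e^{\im\xi\cdot x}Q\|_{L^2(|x|<\ell)}\text{ is negligible}.
\end{equation}
We restrict $\nu$ to a sequence along which $Q$ converges, and define $f$ by \eqref{eq:f}.

{\bf Step 2}. We check \eqref{eq:quiet}. The contribution of $V$ to $\mathfrak n(t)$ is $O((\nu|t|)^{-k})$ for every $k$. The integral of $\mathfrak n$ over $[-T,m-T]$ tends to $0$ by dominated convergence, since in the original coordinates the half space recedes to infinity. On $[m-T,-1]$, property (2) of Definition \ref{def:B} and \eqref{eq:tail} bound the integral by $2\epsilon^2+o(1)$. This gives the first condition.

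For $t\in[-\ell,-1]$ let $Q^\sharp(t)\in\K_m$ realize the distance in $d(t)$. The function $b-Q^\sharp$ is bounded in $H^4$, and is $O(d+\|\eta\|_{W(\Omega_t)}^{3/4})$ in $L^4(\Omega_t)$. By interpolation its norm in $W(\Omega_t)$ is $O(\mathfrak d^{\,c})$ for some $c\in(0,1/2)$. By \eqref{eq:window}, $b-Q^\sharp$ and $\eta$ give negligible contributions to $\int_{-\ell}^{-1}\mathfrak n$. So does $Q^\sharp$, which is bounded in $\mathcal S$. This gives the second condition.

By Remark \ref{rem:f} we can apply Proposition \ref{prop:causal} to $e^{\im\xi\cdot x}f$. We get a solution $\widetilde u$ whose initial datum is $O(\nu^{-4})$ away from $u_0$. For large $\nu$ this datum belongs to $\mathcal B_m$. So $\widetilde u$ is global, and comes with its own functions $\widetilde y,\widetilde b,\widetilde\eta,\widetilde d$. We claim that
\begin{equation}\label{eq:ytilde}
|\widetilde y(t)|\lesssim\langle t\rangle .
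\end{equation}
Only case (T) needs a proof. By compactness there are $\delta\in(0,1)$ and $R$ such that every element of $\K_m$ has $L^4$ norm at least $4\delta$ on $\{|x|<R\}$ and at most $\delta$ outside. By property (3) of Definition \ref{def:B} there is a time $t\in[-C,-1]$, with $C=C(m,\delta)$, at which $d,\widetilde d\le\delta$. Suppose $|y(t)-\widetilde y(t)|>2R$. Take the ball of radius $R$ centered at whichever of the two points has the smaller first coordinate. It lies in the half spaces attached to both solutions. On it one of $u(t),\widetilde u(t)$ has $L^4$ norm at least $3\delta$ and the other at most $2\delta$. This contradicts $\|\widetilde u-u\|_{H^1}\lesssim\nu^{-4}$. So $|y(t)-\widetilde y(t)|\le2R$, and \eqref{eq:ytilde} follows from the Lipschitz bound.

{\bf Step 3}. We remove from $\widetilde u$ everything far from the origin. Let $L=\kappa^{-4m}$; norms in time are now on $[-1,L]$. By the pigeonhole principle, the region $\ell/4<|x|<\ell/2$ contains a spherical shell of width $3\ell^{1/2}$ on which $\widetilde u(-1)$ has mass $O(\ell^{-1/2})$. For a real Lipschitz function $\beta$ we have $|\frac d{dt}\int\beta|\widetilde u|^2|\lesssim\|\nabla\beta\|_{L^\infty}$. So the mass in the middle third of the shell stays negligible up to time $L$. Let $\chi$ be a radial cutoff, equal to $1$ near the origin, which decreases to $0$ across this middle third, with first and second derivatives $O(\ell^{-1/2})$. Define $\widehat u$ by the linear problem
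\begin{equation*}
\D\widehat u=\chi F(\widetilde u),\qquad\widehat u(-1)=e^{\im\xi\cdot x}(Q+f)+\chi f_1 .
\end{equation*}
By Lemma \ref{lem:stab}, $\|\widehat u\|_{S([-1,L])}\lesssim L$. The difference $\widehat u-\chi\widetilde u$ is negligible in $L^2$ at $t=-1$, by \eqref{eq:arrive} and \eqref{eq:atT}. It satisfies $\D(\widehat u-\chi\widetilde u)=-[\Delta,\chi]\widetilde u$, which is $O(\ell^{-1/2})$ in $L^\infty L^2$. Using also interpolation,
\begin{equation}\label{eq:hat}
\widehat u-\chi\widetilde u\text{ is negligible in }L^\infty L^2\cap L^\infty L^4\cap L^2L^\infty .
\end{equation}
Now write
\begin{equation*}
\begin{aligned}
\D\widehat u-F_*(\widehat u)&=\chi F(\widetilde u)-F_*(\widehat u)\\
&=\chi(V-V_*)\widetilde u+\sigma(\chi-\chi^3)|\widetilde u|^2\widetilde u+\big(F_*(\chi\widetilde u)-F_*(\widehat u)\big).
\end{aligned}
\end{equation*}
The three terms in the last line are negligible in $L^1L^2$. By Lemma \ref{lem:smooth}, the first line is bounded by a power of $L$ in $L^1H^{21/20}$. So $\D\widehat u-F_*(\widehat u)$ is negligible in $L^1H^1$. By \eqref{eq:incr} the energy of $\widehat u$ stays bounded. Its $L^2$ and $L^4$ norms are bounded by \eqref{eq:hat}. Therefore $\|\widehat u\|_{L^\infty H^1}\lesssim1$.

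{\bf Step 4}. Consider the Galilean transform
\begin{equation*}
U(t,x)=e^{-\im\xi\cdot x-\im|\xi|^2(t+1)}\,\widehat u\big(t,x+2(t+1)\xi\big),
\end{equation*}
which is just $\widehat u$ in case (P). By Step 3 it satisfies \eqref{eq:U} for $F_*$ on $[-1,L]$. Since $T\gg\ell\gg L$, by \eqref{eq:ytilde} the support of $\chi$ lies in the half space where Definition \ref{def:B} describes $\widetilde u$. By \eqref{eq:hat}, \eqref{eq:ytilde} and \eqref{eq:tail}, the integral in \eqref{eq:ext} is then at most $C\epsilon^2+o(1)$ with $C$ absolute. So Proposition \ref{prop:noret} applies to $U$.

We have $\int\widetilde d^{\,m}dt\le m$, and $\|w\|_{L^{8/3}L^4}\lesssim1$ by the Strichartz estimates. Hence there is $t_*\in[t_0,L]$ with
\begin{equation*}
\widetilde d(t_*)+\|w(t_*)\|_{L^4}\lesssim L^{-1/m}=\kappa^4 .
\end{equation*}
By \eqref{eq:hat}, $\widehat u(t_*)$ is $O(\kappa^4)$ away in $L^4(\R^3)$ from an element of $\K_m$ translated by $\widetilde y(t_*)$. Thus $\|U(t_*)-w(t_*)-Q'\|_{L^4}\lesssim\kappa^4$ for some $Q'$ of the form allowed in Proposition \ref{prop:noret}. For large $\nu$ this contradicts that proposition.
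\qed

\section{Proof of Theorem \ref{thm:free}}\label{sec:free}

By Baire's theorem, the complement of the meagre set in claim (1) of Theorem \ref{thm:main} contains a dense $G_\delta$ set $\mathcal G$. If $u_0\in\mathcal G$ and $u$ resolves, then $J=0$. So $u=\eta\in L^2_tW$ for large $t$, and $F(u)\in L^1_tH^1$ by \eqref{eq:prod}. Hence $e^{-\im t\Delta}u(t)$ converges in $H^1$.
\qed

\begin{remark}\label{rem:small}
We compare Definition \ref{def:res} with the small energy theory. Let $\sigma=1$, assume the four hypotheses of \cite[Sect.~1]{CM}, and let $\|u_0\|_{H^1}$ be small. Denote by $Q_{jz}=z\phi_j+O(|z|^3)$ the standing waves bifurcating from the eigenfunctions $\phi_j$ of $H$. Theorems 5.9 and 6.1 of \cite{CM}, with the coordinates of Sect.~2.2 there, provide small functions $z_j(t)$ and $\eta\in L^\infty H^1\cap L^2W$ such that
\begin{equation*}
\Big\|u-\sum_jQ_{jz_j}-\eta\Big\|_{\Sigma_4}\lesssim\|\eta\|_{L^6}+\sum_{j\neq k}|z_jz_k|\in L^p_t\quad\text{for some }p<\infty .
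\end{equation*}
Each $|z_j|$ has a limit, and at most one of the limits is nonzero. If the $j$--th limit is nonzero, then $z_k\in L^p_t$ for $k\neq j$. So $u$ resolves with $J=0$ and $Q_0=Q_{jz_j}$. For small $0<a<a'$ the set $\{Q_{jz}:a\le|z|\le a'\}$ is a branch. For $j\ge2$ its elements are real up to a phase and change sign, so claim (2) of Theorem \ref{thm:main} applies to it. For $j=1$ the waves are orbitally stable by \cite[Theorem 1.4]{CM}, so all the solutions starting near one of them resolve into ground states.
\end{remark}

\appendix
\section{Appendix: proof of the Splitting Lemma}\label{app:split}

Fix $s$ and put $\tau=|s|$. Let $\zeta=\lambda+\im\mu$ vary in the strip $\mathbb S=\{0<\mu<1\}$. Denote by $\widetilde f(\zeta)\in L^2(\R^2_{\xi'})$ the unitary Fourier transform of $f(x_1+X(s),x')$, evaluated at $(\zeta,\xi')$. For a function $\Phi$ on $\mathbb S$ with values in $L^2(\R^2)$ set
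\begin{equation*}
[\Phi]_k=\operatorname*{ess\,sup}_{0<\mu<1}\ e^{-\tau\mu^2}\big\|\langle(\lambda,\xi')\rangle^k\Phi(\lambda+\im\mu)\big\|_{L^2(d\lambda\,d\xi')}.
\end{equation*}
By the Paley--Wiener theorem, $f\mapsto\widetilde f$ is an isometry from $\{\|f\|_{s,k}<\infty\}$ onto the space of holomorphic $\Phi$ with $[\Phi]_k<\infty$.

{\bf Step 1}. We compute the effect of the free flow. Since $|e^{-\im t\zeta^2}|=e^{2t\lambda\mu}$ and $|s|-|t|=t-s$, we have $\|e^{\im(t-s)\Delta}f\|_{t,k}=[\mathfrak m_t\widetilde f]_k$, where
\begin{equation*}
\begin{aligned}
&\mathfrak m_t(\zeta)=\exp\big(\mu\{(t-s)\gamma(\zeta)-R(t)\}\big),\qquad\gamma(\zeta)=2\lambda+\mu-X'(s),\\
&R(t)=X(t)-X(s)-X'(s)(t-s)=64\big(|t|\log(|t|/\tau)-|t|+\tau\big)\ge0 .
\end{aligned}
\end{equation*}
Let $\mathfrak c(p)=\cosh p-1$. The maximum of $(t-s)\gamma-R(t)$ over $t<0$ is attained at $|t|=\tau e^{-\gamma/64}$, and equals $64\tau(e^{-\gamma/64}-1+\gamma/64)$. This is at most $128\tau\mathfrak c(\gamma/64)\le\frac\tau2\mathfrak c(\gamma/4)$. Therefore
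\begin{equation}\label{eq:m}
\mathfrak m_t\le\exp\big(\tfrac\tau2\mathfrak c(\gamma/4)\big),\qquad\text{and}\quad\mathfrak m_t\le1\text{ if }(t-s)\gamma\le0 .
\end{equation}
Fix a smooth $\chi_0:\R\to[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Let $\chi=\chi_0(\sqrt\tau\,\gamma)$. By \eqref{eq:m}, $\mathfrak m_t\chi\le2$ for $t\ge s$ and $\mathfrak m_t(1-\chi)\le2$ for $t\le s$. So $\chi\widetilde f$ and $(1-\chi)\widetilde f$ obey the bounds of claim (1), but they are not holomorphic.

{\bf Step 2}. We correct them. For $\zeta'=\lambda'+\im\mu'\in\mathbb S$ let
\begin{equation*}
\begin{aligned}
K(\zeta,\zeta')&=\exp\big(-\tau\mathfrak c(\zeta-\zeta')-2\im\tau\mu'(\zeta-\zeta')\big),\\
\Phi(\zeta)&=\frac1\pi\int_{\mathbb S}\frac{K(\zeta,\zeta')}{\zeta-\zeta'}\,\overline\partial\chi(\zeta')\,\widetilde f(\zeta')\,d\lambda'd\mu' .
\end{aligned}
\end{equation*}
The kernel $K$ is holomorphic in $\zeta$ and equals $1$ for $\zeta=\zeta'$. So $\overline\partial\Phi=\widetilde f\,\overline\partial\chi$ in $\mathbb S$. The functions
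\begin{equation}\label{eq:Pi}
\widetilde{\Pi_s^+f}=\chi\widetilde f-\Phi,\qquad\widetilde{\Pi_s^-f}=(1-\chi)\widetilde f+\Phi
\end{equation}
are therefore holomorphic, and we take \eqref{eq:Pi} as the definition of $\Pi_s^\pm$. Measurability in $s$ is clear from the formulas.

Write $\zeta-\zeta'=p+\im y$, so that $|y|\le1$. We have
\begin{equation*}
\Re\mathfrak c(p+\im y)=\mathfrak c(p)\cos y-(1-\cos y)\ge\tfrac12\mathfrak c(p)-\tfrac12y^2
\end{equation*}
and $\mu^2-\mu'^2=2\mu'y+y^2$. Hence
\begin{equation}\label{eq:K}
e^{-\tau\mu^2}|K(\zeta,\zeta')|\le e^{-\tau\mu'^2}\exp\big(-\tfrac\tau2\mathfrak c(p)-\tfrac\tau2y^2\big).
\end{equation}
If $\overline\partial\chi(\zeta')\neq0$, then $|\gamma(\zeta)|\le2|p|+|y|+\tau^{-1/2}$. The function $\mathfrak c$ is even and convex, and $\mathfrak c(y)\le y^2$ on $[-1,1]$. So \eqref{eq:m} gives
\begin{equation*}
\mathfrak m_t(\zeta)\le\exp\big(\tfrac\tau4\mathfrak c(p)+\tfrac\tau8y^2+\tfrac18\big).
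\end{equation*}
We combine this with \eqref{eq:K}, with $\mathfrak c(p)\ge p^2/2$ and with $|\overline\partial\chi|\lesssim\sqrt\tau$. Minkowski's inequality yields, for every $t$,
\begin{equation}\label{eq:Phi}
[\mathfrak m_t\Phi]_k\lesssim[\widetilde f]_k\int_\C\frac{\sqrt\tau\,\langle z\rangle}{|z|}e^{-\tau|z|^2/8}d^2z\lesssim[\widetilde f]_k .
\end{equation}
Together with Step 1 this proves claim (1).

{\bf Step 3}. Since $X(s)+\tau X'(s)=-64\tau$, for a function $h$ we have
\begin{equation*}
\big\|e^{\mu x_1}e^{-\im(1+s)\Delta}h\big\|_{L^2}=e^{-\tau\mu^2}\big\|\mathfrak m'\,\widetilde h(\cdot+\im\mu)\big\|_{L^2},
\end{equation*}
where, with $\gamma_+=\max(\gamma,0)$,
\begin{equation*}
\mathfrak m'=\exp\big(\mu\{(\tau-1)\gamma-X'(s)+\mu-64\tau\}\big)\le\exp\big(\mu\tau(\gamma_+-64)\big).
\end{equation*}
Let $\mu\ge1/2$. On the support of $\chi$ we have $\gamma\le1$, and so $\mathfrak m'\le e^{-\tau}$. In the integral defining $\Phi$ we have $\gamma_+\le2|p|+2\le\frac14\mathfrak c(p)+10$, and so $\mathfrak m'\le e^{-\tau}\exp(\frac\tau4\mathfrak c(p))$. We argue as for \eqref{eq:Phi} and let $\mu\to1$. This proves claim (2).

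Finally, $\chi$ and $\overline\partial\chi$ vanish for $\lambda>\nu$. So in the estimate of $\Pi_s^+f$ at $t=s$ we can replace $\widetilde f$ by its restriction to $\{\lambda\le\nu\}$. This proves claim (3).
\qed

\end{document}
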